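\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A jump in an arbitrary measure: Fisher--Hartwig exponents,\\
mesoscopic universality and entanglement entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
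We insert jumps and algebraic singularities into an arbitrary compactly supported measure on the
real line. If they are placed at Lebesgue points where the density is positive, the Hankel
determinants obey the Fisher--Hartwig power law. No smoothness, Szeg\H{o} condition or regularity
is assumed. The reason is that at such points the Christoffel--Darboux kernel is universal on all
scales between $1/n$ and $1$. We prove this also for varying measures, under a condition on the
diagonal of the kernel alone, and deduce the mesoscopic central limit theorem.

In terms of Jacobi matrices, we obtain the Landau--Widom law for truncated spectral projections
almost everywhere on the essential support of the absolutely continuous spectrum, with an optimal
remainder. For every ergodic Jacobi matrix with bounded, nondegenerate coefficients, and almost
every Fermi energy, the entanglement entropy of $2n$ sites is asymptotic to $\frac13\log n$ if the
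Lyapunov exponent vanishes, and is bounded in probability otherwise.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

The limit theorems of Szeg\H{o} describe the Toeplitz and Hankel determinants of a regular weight.
Fisher and Hartwig predicted that each jump or algebraic singularity of the weight multiplies the
determinant of order $n$ by a power of $n$, with an exponent that depends on the singularity only.
When the rest of the weight is smooth, this is now known with great precision. See \cite{DIK} for
the circle, the interval and the history of the problem, \cite{IK,Ch} for exponential weights on
the line, and \cite{CMNN} for a recent extension to the circular $\beta$-ensemble.

Let $\Xi_c(x)=1$ for $x<0$ and $\Xi_c(x)=c^2>0$ for $x\ge0$. Foulqui\'e Moreno,
Mart\'{\i}nez-Finkelshtein and Sousa \cite{FMS} used the Riemann--Hilbert method to study the
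polynomials orthogonal with respect to $(1-x)^\alpha(1+x)^\beta h(x)\,\Xi_c(x)$, with $h$ analytic
and positive. They found two effects of the jump. On the scale $1/n$, the Christoffel--Darboux (CD)
kernel tends to a confluent hypergeometric kernel instead of the sine kernel. In addition, the phase
of the polynomials at the jump drifts by $\frac{\log c}{\pi}\log n$. This drift reappears in the
recurrence coefficients, as Magnus \cite{Mag} had conjectured.

The first effect is now understood for general measures. After the work of Lubinsky \cite{Lu1},
Eichinger, Luki\'c and Simanek \cite{ELS} obtained the sine kernel from a purely local condition,
and Eichinger, Luki\'c and Woracek \cite{ELW} found necessary and sufficient conditions for it and
for the kernel of \cite{FMS}; for two-sided Jacobi matrices see \cite{ELY}. These theorems concern
a bounded number of zeros. The drift and the Fisher--Hartwig exponent are of a different nature:
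each of the $\log_2 n$ dyadic scales between $1/n$ and $1$ contributes equally to them. The earlier
results known to us on these scales require smoothness of the weight or quantitative information on
the recurrence coefficients.

In this paper we show that a Lebesgue point is enough.

Let $d\mu=w\,dx+d\mu_s$ be a positive measure on $\R$ with infinite support and finite moments,
$\mu_s$ being its singular part. We denote by $p_n(x)=k_nx^n+\dots$, $k_n>0$, its orthonormal
polynomials, so that $xp_n=a_{n+1}p_{n+1}+b_np_n+a_np_{n-1}$, and we put
\[
D_n(\mu)=\det\Big(\int x^{i+j}d\mu\Big)_{i,j=0}^{n-1},\qquad
K_n(x,y)=\sum_{k=0}^{n-1}p_k(x)p_k(y).
\]
Write $I_\eta=(\xi-\eta,\xi+\eta)$. We call $\xi$ a \emph{positive Lebesgue point} of $\mu$ if
$0<w(\xi)<\infty$ and
\[
\int_{I_\eta}|w(x)-w(\xi)|\,dx+\mu_s(I_\eta)=o(\eta),\qquad \eta\to0 .
\]
Almost every point of $\{w>0\}$ has this property.

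We also need a wider class of points, which is stable under the insertion of singularities. Say that
a sequence of measures \emph{fills the line} if it converges, in total variation on each bounded set,
to a measure $v(x)\,dx$ with $v\in L^1_{\rm loc}(\R)$ and $v>0$ a.e. A point $\xi\in\supp\mu$ is a
\emph{bulk point} if every sequence $\eta\to0$ has a subsequence along which the measures
$\mu(\xi+\eta\,\cdot)/\mu(I_\eta)$ fill the line. Positive Lebesgue points are bulk points, and so are
jumps and interior algebraic or logarithmic singularities of an otherwise continuous positive weight.

\subsection{Hankel determinants and zeros}

Let $Z_n(\xi;\mu)$ be the number of zeros of $p_n$ in $[\xi,\infty)$.

\begin{thm}\label{thm:FH}
Let $\mu$ have compact support, and let $\xi_1,\dots,\xi_m$ be distinct positive Lebesgue points of
$\mu$. For $\gamma_j>-1$ and $c_j>0$ set
\[
d\widetilde\mu(x)=\prod_{j=1}^m|x-\xi_j|^{\gamma_j}\,\Xi_{c_j}(x-\xi_j)\,d\mu(x).
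\]
Then, as $n\to\infty$, with $k_n=k_n(\mu)$,
\[
\frac{D_n(\widetilde\mu)}{D_n(\mu)}
=\prod_{j=1}^m k_n^{-\gamma_j}\;c_j^{\,2Z_n(\xi_j;\mu)}\;
n^{\gamma_j^2/4+(\log c_j)^2/\pi^2+o(1)} .
\]
\end{thm}

Here the support may be a Cantor set, and $\mu$ may have a dense singular part. The exponents are
those of \cite{DIK,IK}. We make no claim about a constant factor; compare Proposition~\ref{prop:sharp}.
The phase drift of \cite{FMS} is equally general.

\begin{corollary}\label{cor:zeros}
If $\xi$ is a bulk point of a compactly supported measure $\mu$, then
\[
Z_n\big(\xi;\Xi_c(\cdot-\xi)\mu\big)-Z_n(\xi;\mu)=\frac{\log c}{\pi^2}\,\log n+o(\log n).
\]
\end{corollary}

\subsection{The kernel on intermediate scales}

The orthogonal polynomial ensemble of $\mu$ is the probability measure on $\R^n$ proportional to
$\prod_{i<j}(x_i-x_j)^2\prod_i d\mu(x_i)$. Put $X_n(g)=\sum_i g(x_i)$ and
\[
d\varrho_n(x)=K_n(x,x)\,d\mu(x),\qquad
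d\Lambda_n(x,y)=(x-y)^2K_n(x,y)^2\,d\mu(x)\,d\mu(y).
\]
Since the ensemble is determinantal, $X_n(g)$ has mean $\int g\,d\varrho_n$, and
\begin{equation}\label{var}
\Var X_n(g)=\frac12\iint\Big(\frac{g(x)-g(y)}{x-y}\Big)^2d\Lambda_n(x,y)\le\int g^2\,d\varrho_n .
\end{equation}
We rescale $\Lambda_n$ around $\xi$ by setting
$\Lambda_n^\eta(A)=\eta^{-2}\Lambda_n((\xi,\xi)+\eta A)$.

\begin{thm}\label{thm:meso}
Let $\eta=\eta_n>0$, and assume one of the following conditions.
\begin{enumerate}
\item[(a)] $\mu$ has compact support, $\xi$ is a bulk point of $\mu$, $\eta\to0$ and $n\eta\to\infty$.
\item[(b)] $\mu=\mu_n$ and $\xi=\xi_n$ depend on $n$ in an arbitrary way, $\varrho_n(I_\eta)\to\infty$,
and the measures $\varrho_n(\xi+\eta\,\cdot)/\varrho_n(I_\eta)$ fill the line.
\end{enumerate}
Then, in the sense of weak convergence of finite measures on $\R^2$,
\begin{equation}\label{kernel}
\frac{d\Lambda_n^\eta(x,y)}{(1+x^2)(1+y^2)}\longrightarrow\frac1{2\pi^2}\,\frac{dx\,dy}{(1+x^2)(1+y^2)} .
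\end{equation}
Moreover, for every real $f\in C^1_c(\R)$, with $f_n(x)=f((x-\xi)/\eta)$,
\begin{equation}\label{clt}
\log\frac{D_n(e^{f_n}\mu)}{D_n(\mu)}-\int f_n\,d\varrho_n\longrightarrow\frac{\sigma_f^2}2,\qquad
\sigma_f^2=\frac1{4\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy .
\end{equation}
In particular, $X_n(f_n)$ minus its mean converges in law to a centered Gaussian of variance $\sigma_f^2$.
\end{thm}

Formula \eqref{kernel} is what the sine kernel gives when $\sin^2$ is replaced by its mean value.
Breuer and Duits \cite{BD} proved the mesoscopic central limit theorem assuming a rate of convergence
of the recurrence coefficients, which covers Jacobi weights with an analytic factor. Part (b) says that
the diagonal of the kernel determines the fluctuations. On the scale $1/n$, a principle of this kind is
due to Lubinsky \cite{Lu2}. Weak convergence would not suffice in (b), as one sees from measures
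concentrated almost entirely on $n$ equally spaced atoms.

\begin{corollary}\label{cor:RMT}
Let $d\mu_n=e^{-nV(x)}dx$, where $V$ is continuous on $\R$ and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$.
Assume that the equilibrium measure of $V$ has a continuous positive density near $\xi$. Then
\eqref{kernel} and \eqref{clt} hold whenever $\eta\to0$ and $n\eta\to\infty$, and
\[
\log\frac{D_n(\Xi_c(\cdot-\xi)\mu_n)}{D_n(\mu_n)}
=2\varrho_n([\xi,\infty))\log c+\frac{(\log c)^2}{\pi^2}\log n+o(\log n).
\]
\end{corollary}

For analytic or sufficiently smooth $V$, such results are found in \cite{La,BL,BMP,Ch}.

\subsection{Truncated spectral projections}

Let $J$ be a bounded Jacobi matrix, $(Jx)_k=a_kx_{k-1}+b_kx_k+a_{k+1}x_{k+1}$ with $a_k>0$, on
$\{0,1,\dots\}$ or on $\Z$. Let $\chi_n$ be the projection onto the sites $0\le k<n$ in the first case,
and onto $-n\le k<n$ in the second. For $E\in\R$ put
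\[
A_n=\chi_n\one_{(-\infty,E)}(J)\chi_n,\qquad
S_n(E)=\tr\big(-A_n\log A_n-(1-A_n)\log(1-A_n)\big).
\]
The number $S_n(E)$ is the entanglement entropy of free fermions with one-particle Hamiltonian $J$ and
Fermi energy $E$. If $J$ is the one-sided matrix of $\mu$, then
\begin{equation}\label{detA}
\det\big(1+(e^s-1)A_n\big)=D_n\big(e^{s\one_{(-\infty,E)}}\mu\big)\big/D_n(\mu),
\end{equation}
so that the spectrum of $A_n$ is again a question about a jump.

For translation invariant operators the entropy grows like $\log n$, by the formula of Landau and Widom
\cite{LW} and its relatives \cite{JK,LSS}. For Schr\"odinger operators in the continuum, the formula was
extended to periodic potentials by Pfirsch and Sobolev \cite{PfS}, and to compactly supported ones by
M\"uller and Schulte \cite{MS}. In the regime of Anderson localization the entropy stays bounded
\cite{PS,EPS}. How its growth is related to the spectral type in general is the question discussed in
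\cite{MPS}. On the lattice, we find that absolutely continuous spectrum always produces the logarithm,
and always with the same coefficient.

\begin{thm}\label{thm:LW}
Let $h$ be Riemann integrable on $[0,1]$, with $|h(t)|\le C(t(1-t))^p$ for some $p>0$, and set
$\mathcal I(h)=\int_0^1\frac{h(t)}{t(1-t)}\,dt$.
\begin{enumerate}
\item[(i)] If $J$ is one-sided and $E$ is a bulk point of its spectral measure, then
\[
\tr h(A_n)=\frac{\mathcal I(h)}{2\pi^2}\log n+o(\log n).
\]
\item[(ii)] Let $J$ be two-sided, and let $E$ be a bulk point of the spectral measures of both of its
restrictions, to $k\ge0$ and to $k<0$. If $h(t)=h(1-t)$, then
\[
\tr h(A_n)=\frac{\mathcal I(h)}{\pi^2}\log n+o(\log n).
\]
\end{enumerate}
In particular, $S_n(E)/\log n$ tends to $1/6$ in case \textup{(i)} and to $1/3$ in case \textup{(ii)}.
\end{thm}

Now let $(a_k,b_k)_{k\in\Z}$ be a stationary ergodic sequence, with $a_k$, $1/a_k$ and $b_k$ bounded, and
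let $\mathcal L(E)\ge0$ be its Lyapunov exponent.

\begin{thm}\label{thm:erg}
For Lebesgue almost every $E$ with $\mathcal L(E)=0$, almost surely $S_n(E)/\log n\to1/3$. For every $E$
with $\mathcal L(E)>0$, the random variables $S_n(E)$ are bounded in probability.
\end{thm}

For instance, take $a_k=1$ and $b_k=2\lambda\cos2\pi(k\alpha+\theta)$, with $\alpha$ any irrational number
and $\theta$ uniform on $[0,1]$. The exponent equals $\max(0,\log|\lambda|)$ on the spectrum \cite{BJ} and is
positive off it. Thus for $|\lambda|<1$ the entropy is asymptotic to $\frac13\log n$ at almost every energy
in the spectrum, while for $|\lambda|>1$ it is bounded in probability at every energy.

The remainder in Theorem~\ref{thm:LW} cannot be improved, even for continuous weights.

\begin{proposition}\label{prop:sharp}
For every positive sequence $\varepsilon_n\to0$ there is a compactly supported measure, given on $(-1,1)$ by
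a continuous positive weight, such that at $E=0$
\[
\limsup_{n\to\infty}\frac1{\varepsilon_n\log n}\Big|\tr(A_n-A_n^2)-\frac{\log n}{2\pi^2}\Big|=\infty .
\]
\end{proposition}

The proofs, given in Section~\ref{sec:proofs}, rest on the analysis in Section~\ref{sec:weyl} of the two Weyl
functions at the $n$-th site. The main step is Proposition~\ref{prop:key}: their transmission coefficient,
which never exceeds $1$, is forced to tend to $1$ by the Cauchy--Schwarz inequality. The way this inequality
is used goes back to the proof of Rakhmanov's theorem by M\'at\'e, Nevai and Totik \cite{MNT}. The conclusion
is a small scale counterpart of the theorems of Breimesser and Pearson \cite{BP} and Remling \cite{Rem} on
reflectionless limits. Rescaled Weyl functions and tangent measures were brought into the study of
universality in \cite{ELS,ELW}. Proposition~\ref{prop:sharp} is proved in Section~\ref{sec:sharp}.

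\section{The analysis of the Weyl functions}\label{sec:weyl}

Throughout this section $\xi=0$, and $z$ lies in the upper half plane $\C^+$.

\subsection{Identities for a fixed degree}

Fix $\mu$ and $n\ge1$, and define
\[
u_k(z)=\int\frac{p_k(x)\,d\mu(x)}{x-z},\qquad M_-=\frac{p_n}{p_{n-1}},\qquad M_+=-\frac{u_n}{u_{n-1}} .
\]
By orthogonality,
\begin{equation}\label{orth}
\int\frac{q(x)p_k(x)}{x-z}\,d\mu(x)=q(z)u_k(z)\qquad\text{if }\deg q\le k .
\end{equation}
The choice $q=p_k$ shows that $u_k\ne0$. From the CD formula and $\int K_n(x,z)\,d\mu(x)=1$ we get
\begin{equation}\label{wr}
a_n|p_{n-1}|^2\Im M_-=K_n(z,\bar z)\Im z,\qquad a_n(u_np_{n-1}-u_{n-1}p_n)=1 .
\end{equation}
The second identity can be written as $a_np_{n-1}u_{n-1}=-1/(M_++M_-)$.

It is convenient to allow a change of basis in the span of $p_{n-1}$ and $p_n$. For
$\zeta=\alpha+i\beta\in\C^+$ put
\[
e_1=\sqrt{a_n\beta}\;p_{n-1},\qquad e_2=\sqrt{a_n/\beta}\;(p_n+\alpha p_{n-1}),\qquad
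N_\pm=\frac{M_\pm\mp\alpha}{\beta}.
\]
For every $\zeta$,
\begin{equation}\label{CD}
(x-y)K_n(x,y)=e_2(x)e_1(y)-e_1(x)e_2(y),
\end{equation}
and by \eqref{orth} and \eqref{wr},
\begin{equation}\label{H}
\mathbf H_\zeta(z):=\Im\int\frac{\big(e_i(x)e_j(x)\big)_{i,j=1}^2}{x-z}\,d\mu(x)
=\Im\left[\frac1{N_++N_-}\begin{pmatrix}-1&N_+\\N_+&N_+N_-\end{pmatrix}\right].
\end{equation}
A direct computation gives the determinant of this matrix:
\begin{equation}\label{T}
T(z):=4\det\mathbf H_\zeta(z)=\frac{4\Im M_+\Im M_-}{|M_++M_-|^2}
=1-\left|\frac{N_++\overline{N_-}}{N_++N_-}\right|^2 .
\end{equation}
This is the transmission coefficient; it does not depend on $\zeta$. As $\mathbf H_\zeta$ is positive definite
and $\Im M_->0$, both $M_\pm$ map $\C^+$ into itself.

Let $H_{ij}$ be the entries of $\mathbf H_\zeta(z)$ for $\zeta=i$. For general $\zeta$ the trace equals
$\beta H_{11}+\beta^{-1}(H_{22}+2\alpha H_{12}+\alpha^2H_{11})$. Minimizing over $\alpha$ and then over $\beta$,
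\begin{equation}\label{min}
\min_{\zeta\in\C^+}\tr\mathbf H_\zeta(z)=\sqrt{T(z)} .
\end{equation}
On the other hand, if $\zeta=M_+(i\eta)$, then $N_+(i\eta)=i$ and \eqref{H} gives
\begin{equation}\label{trace1}
\tr\mathbf H_\zeta(i\eta)=\int\frac{\eta\,(e_1^2+e_2^2)}{x^2+\eta^2}\,d\mu=1 .
\end{equation}
By \eqref{CD}, the density of $\Lambda_n$ with respect to $\mu\times\mu$ is at most
$(e_1^2+e_2^2)(x)\,(e_1^2+e_2^2)(y)$. Hence for all $\mu$, $n$ and $\eta$,
\begin{equation}\label{apriori}
\iint\frac{d\Lambda_n^\eta(x,y)}{(1+x^2)(1+y^2)}\le1 .
\end{equation}

We compare $\mu$ with its Bernstein--Szeg\H{o} approximations
\[
d\nu_\zeta=\frac{dx}{\pi(e_1^2+e_2^2)}=\frac{\Im\zeta\;dx}{\pi a_n|p_n+\zeta p_{n-1}|^2}.
\]
The first assertion below is the classical estimate for the Weyl disk.

\begin{lemma}\label{lem:BS}
For all $\zeta,z\in\C^+$,
\begin{gather}
\left|\int\frac{d(\nu_\zeta-\mu)(x)}{x-z}\right|\le\frac1{K_n(z,\bar z)\Im z},\label{disk}\\
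\int\frac{d\varrho_n(x)}{x-z}=-\frac{p_{n-1}'}{p_{n-1}}-\frac{M_-'}{M_-+M_+},\qquad
\int\frac{K_n(x,x)\,d\nu_\zeta(x)}{x-z}=-\frac{p_{n-1}'}{p_{n-1}}-\frac{M_-'}{M_-+\zeta}.\label{stK}
\end{gather}
\end{lemma}

\begin{proof}
Let $m(z)=\int(x-z)^{-1}d\mu$. Then $q_k=u_k-mp_k$ is a real polynomial of degree less than $k$, and the second
identity in \eqref{wr} holds with $q_k$ in place of $u_k$. The polynomial $P=p_n+\zeta p_{n-1}$ has no zeros in
the closed upper half plane. The rational function $m_\zeta=-(q_n+\zeta q_{n-1})/P$ vanishes at infinity and has
imaginary part $\Im\zeta/(a_n|P|^2)$ on $\R$, so it is the Stieltjes transform of $\nu_\zeta$. If $\zeta$ is
replaced by $M_+(z)$, the same expression gives $m(z)$. Therefore
\[
m_\zeta-m=\frac1{a_np_{n-1}^2}\Big(\frac1{M_-+M_+}-\frac1{M_-+\zeta}\Big).
\]
The two fractions in parentheses lie in one disk of diameter $1/\Im M_-$, and \eqref{disk} follows from \eqref{wr}.

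Next, $K_n(x,x)=a_n(p_n'p_{n-1}-p_{n-1}'p_n)$. By \eqref{orth}, the transform of $\varrho_n$ equals
$a_nu_{n-1}(p_n'+M_+p_{n-1}')$, which is the first formula in \eqref{stK}. The right hand side of the second
is $-P'/P$, and its imaginary part on $\R$ is $K_n(x,x)\Im\zeta/(a_n|P|^2)$.
\end{proof}

\subsection{Absence of reflection}

In this subsection $\mu$, $n$ and $\eta$ run through a sequence, whose index we omit.

\begin{proposition}\label{prop:key}
Suppose there is a sequence of positive continuous functions $\psi$ such that the measures
$(\psi\mu)(\eta\,\cdot)$ fill the line, with limit $v\,dx$, and such that
$(\psi\nu_\zeta)(\eta\,\cdot)\to v\,dx$ vaguely for every sequence $\zeta$ in $\C^+$. Then, with the choice
$\zeta=M_+(i\eta)$,
\begin{equation}\label{free}
N_\pm(\eta z)\longrightarrow i\qquad\text{locally uniformly in }\C^+ .
\end{equation}
Furthermore, \eqref{kernel} holds, and
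\begin{equation}\label{ratio}
\frac{\eta\,|M_-'(i\eta)|}{\Im M_-(i\eta)}\to0,\qquad
\frac{\int_{I_{\eta/2}}q^2\,d\mu}{\int_{I_\eta}q^2\,d\mu}\to\frac12 ,
\end{equation}
the latter uniformly over the nonzero real linear combinations $q$ of $p_{n-1}$ and $p_n$.
\end{proposition}

\begin{proof}
First let $\zeta$ be any sequence, and put $\tau(A)=\frac\pi\eta\int_{\eta A}(e_1^2+e_2^2)\,d\mu$. For a bounded
interval $A$, the Cauchy--Schwarz inequality gives
\[
\tau(A)\cdot(\psi\nu_\zeta)(\eta A)\ge\frac1\eta\Big(\int_{\eta A}\sqrt{\psi w}\,dx\Big)^2
=\Big(\int_A\sqrt{\eta\,\psi(\eta x)w(\eta x)}\,dx\Big)^2 .
\]
The function under the last root is the density of the absolutely continuous part of $(\psi\mu)(\eta\,\cdot)$,
so it tends to $v$ in $L^1(A)$. Thus
\[
\liminf\tau(A)\ge\Big(\int_A\sqrt v\,dx\Big)^2\Big/\int_Av\,dx .
\]
Divided by $|A|$, the right hand side tends to $1$ as $A$ shrinks to almost any point, because $v>0$ a.e. Sum over
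the dyadic intervals of a given length, let the length tend to zero, and apply Fatou's lemma. We obtain
$\liminf\int\phi\,d\tau\ge\int\phi\,dx$ for every continuous $\phi\ge0$. When $\phi$ is the Poisson kernel at $z$,
this reads
\[
\liminf\tr\mathbf H_\zeta(\eta z)\ge1 .
\]
Since the sequence $\zeta$ was arbitrary, \eqref{min} and \eqref{T} show that $T(\eta z)\to1$ for each $z\in\C^+$.

Now take $\zeta=M_+(i\eta)$. The maps $z\mapsto N_+(\eta z)$ of $\C^+$ into itself fix $i$, so they are locally
bounded. From \eqref{T} and the inequality $|N_++N_-|\le|N_++\overline{N_-}|+2\Im N_+$ we get
$N_+(\eta z)+\overline{N_-(\eta z)}\to0$. Hence the maps $N_-(\eta z)$ are locally bounded as well, and every
subsequential limit of $N_+(\eta z)$ is both holomorphic and antiholomorphic. This proves \eqref{free}, and the first
limit in \eqref{ratio} follows by differentiation.

By \eqref{H} and \eqref{free}, $\mathbf H_\zeta(\eta z)$ tends to half the identity matrix. A finite measure on
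$\R\cup\{\infty\}$ is determined by its Poisson integral. Therefore the measures
$\tau_{ij}(A)=\eta^{-1}\int_{\eta A}e_ie_j\,d\mu$ satisfy
\[
\frac{d\tau_{ij}(x)}{1+x^2}\longrightarrow\frac{\delta_{ij}\,dx}{2\pi(1+x^2)}\qquad\text{weakly}.
\]
This gives the second limit in \eqref{ratio}. It also gives \eqref{kernel}, since by \eqref{CD}
\[
\Lambda_n^\eta=\tau_{11}\times\tau_{22}+\tau_{22}\times\tau_{11}-2\,\tau_{12}\times\tau_{12}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:b}
Proposition~\ref{prop:key} applies under condition \textup{(b)} of Theorem~\ref{thm:meso}.
\end{lemma}

\begin{proof}
Take $\psi(x)=K_n(x,x)/\varrho_n(I_\eta)$. By the Schwarz--Pick lemma, $|M_-'|\le\Im M_-/\Im z$. So, by
\eqref{stK}, the Stieltjes transform of $K_n(x,x)\,d(\nu_\zeta-\mu)$ is bounded by $2/\Im z$. This bound is invariant
under dilations. A function $\phi\in C_c^2(\R)$ has a compactly supported extension to $\C$ whose
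$\bar\partial$-derivative is $\OO(|\Im z|)$, and the Cauchy--Green formula yields
\[
\left|\int\phi(x/\eta)K_n(x,x)\,d(\nu_\zeta-\mu)(x)\right|\le C_\phi .
\]
It remains to divide by $\varrho_n(I_\eta)\to\infty$.
\end{proof}

\subsection{Bulk points}

We need estimates that are uniform along deformations of the measure. Call a family $\MM$ of measures supported in
$(-1,1)$ \emph{uniform} if
\begin{itemize}
\item $\inf_{\mu\in\MM}\mu(I_\eta)/\mu(\R)>0$ for each $\eta>0$, and
\item every sequence of pairs $(\mu,\eta)$ with $\mu\in\MM$ and $\eta\to0$ has a subsequence along which
$\mu(\eta\,\cdot)/\mu(I_\eta)$ fills the line.
\end{itemize}
A single measure with a bulk point at the origin is an example. For the rest of the section $\mu$ belongs to a fixed
uniform family, and the constants depend on the family only.

By the second property, $\mu(I_{2\eta})/\mu(I_\eta)$ stays in a compact subset of $(1,\infty)$ for small $\eta$.
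Together with the first, this gives $a\in(0,1/2]$, a positive integer $N$ and a constant $C$ such that
\begin{equation}\label{doubling}
C^{-1}\Big(\frac{\eta'}\eta\Big)^a\le\frac{\mu(I_{\eta'})}{\mu(I_\eta)}\le C\Big(\frac{\eta'}\eta\Big)^N,
\qquad0<\eta\le\eta'\le1 .
\end{equation}
The upper bound is also valid for $\eta'>1$.

Define the microscopic scale $\ell_n=\ell_n(\mu)$ by
\[
\omega_n(\eta)=\mu(I_\eta)\sup_{x\in I_\eta}K_n(x,x),\qquad\ell_n=\sup\{\eta\le1:\ \omega_n(\eta)\le1\}.
\]
The function $\omega_n$ is nondecreasing and left continuous, so $\omega_n(\ell_n)\le1$. Also,
$1=\ell_1\ge\ell_2\ge\dots>0$. A sequence of triples $(\mu,n,\eta)$ is \emph{mesoscopic} if $\eta\to0$ and
$\eta/\ell_n\to\infty$.

\begin{lemma}\label{lem:a}
The conclusions of Proposition~\ref{prop:key} hold along every mesoscopic sequence.
\end{lemma}

\begin{proof}
Take the constant function $\psi=1/\mu(I_\eta)$, and write $\widehat\mu=(\psi\mu)(\eta\,\cdot)$ and
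$\widehat\nu=(\psi\nu_\zeta)(\eta\,\cdot)$. It suffices to argue along subsequences, so we may assume that
$\widehat\mu$ fills the line, with limit $v\,dx$. We must show that $\widehat\nu\to v\,dx$ vaguely.

Since $\omega_n(2\ell_n)>1$, there is a point $\eta x_*\in I_{2\ell_n}$ with
$K_n(\eta x_*,\eta x_*)>1/\mu(I_{2\ell_n})$. Note that $x_*\to0$. The zeros of $p_k$ are real, so
$|p_k(x+iy)|\ge|p_k(x)|$. By \eqref{disk} and \eqref{doubling}, for each real $y\ne0$,
\[
\left|\int\frac{d(\widehat\nu-\widehat\mu)(x)}{x-x_*-iy}\right|\le\frac{\mu(I_{2\ell_n})}{|y|\,\mu(I_\eta)}
\longrightarrow0 .
\]
Let $R(x)=\prod_{k=1}^N(x^2+k^2)^{-1}$. By \eqref{doubling}, the measures $R(x-x_*)\,d\widehat\mu$ are tight, so
they converge weakly to $Rv\,dx$. Expand $R(x)$ and $R(x)/(x-iy)$, $y\notin\Z$, in partial fractions. The last
display then shows that the measures $R(x-x_*)\,d\widehat\nu$ have bounded mass, and that each of their vague limits
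has the same Stieltjes transform as $Rv\,dx$ at the points $iy$, $y\notin\Z$. Hence each such limit is $Rv\,dx$.
\end{proof}

\subsection{Estimates across the scales}

\begin{lemma}\label{lem:scales}
Let $\delta>0$. Uniformly in $\mu\in\MM$:
\begin{enumerate}
\item[(i)] $K_n(0,0)\ge C^{-1}/\mu(I_{1/n})$ and $\ell_n\le C/n$;
\item[(ii)] $\displaystyle\int\frac{d\varrho_n(x)}{1+(x/\eta_*)^2}\le C_\delta$, where $\eta_*=n^{-1-\delta}$;
\item[(iii)] $\ell_n\ge n^{-1-2\delta}$ for all large $n$;
\item[(iv)] $\varrho_n(I_\eta)\le C(\eta/\ell_n)^a$ for $\eta\le\ell_n$;
\item[(v)] $\Lambda_n(I_\eta\times I_{\eta'})\le C\eta'^{\,2}\,(\eta/\eta')^{a/2}\min(1,\eta'/\ell_n)^a$ for
$0<\eta\le\eta'\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $r$ be the largest odd integer with $N(r-1)<n$, so that $r\ge n/(2N)$. The polynomial
$q(x)=\big(\sin(r\arcsin x)/(rx)\big)^N$ has degree less than $n$, equals $1$ at the origin, and is bounded by
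$\min(1,|rx|^{-N})$ on $[-1,1]$. By the extremal property of the kernel and \eqref{doubling},
\[
1/K_n(0,0)\le\int q^2d\mu\le C\mu(I_{1/n}).
\]
Since $\omega_n(\ell_n)\le1$, it follows that $\mu(I_{\ell_n})\le C\mu(I_{1/n})$. The lower bound in
\eqref{doubling} now gives $\ell_n\le C/n$.

(ii) Fix $\varepsilon\in(0,1)$. By Lemma~\ref{lem:a}, there is an $L$ such that the second ratio in \eqref{ratio}
is at most $2^{\varepsilon-1}$ whenever $L\ell_n\le\eta\le1/L$. We iterate this, and use monotonicity on the boundedly
many remaining dyadic scales. For all $n$ and all real $q$ in the span of $p_{n-1}$ and $p_n$, we get
\begin{equation}\label{holder}
\int_{I_\eta}q^2d\mu\le C_\varepsilon\Big(\frac\eta{\eta'}\Big)^{1-\varepsilon}\int_{I_{\eta'}}q^2d\mu,
\qquad\ell_n\le\eta\le\eta'\le1 .
\end{equation}
Given $\eta\le1$, let $k\le n$ be the largest index with $\ell_k\ge\eta$. Then
$\varrho_k(I_\eta)\le\omega_k(\eta)\le1$. For $k<j\le n$, apply \eqref{holder} in degree $j$, with $q=p_{j-1}$ and
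$\eta'=1$. Adding up,
\[
\varrho_n(I_\eta)\le1+C_\varepsilon\,n\,\eta^{1-\varepsilon},
\]
and this is trivially true for $\eta>1$. Choose $\varepsilon$ with $(1+\delta)(1-\varepsilon)=1$. The integral in
(ii) is at most $4\sum_{j\ge0}4^{-j}\varrho_n(I_{2^j\eta_*})$, which is then bounded.

(iii) Otherwise there is a mesoscopic sequence with $\eta=\eta_*$. Along it, by \eqref{kernel},
\[
\varrho_n(I_\eta)\ge\iint_{I_\eta\times I_\eta}K_n(x,y)^2\,d\mu\,d\mu
\ge\iint_{(-1,1)^2}\frac{d\Lambda_n^\eta(x,y)}{(x-y)^2}\longrightarrow\infty,
\]
in contradiction with (ii).

(iv) Since $\omega_n(\ell_n)\le1$, we have $\varrho_n(I_\eta)\le\mu(I_\eta)/\mu(I_{\ell_n})$. Apply \eqref{doubling}.

(v) Let $\eta\ge\ell_n$, and take $\zeta=M_+(i\eta')$. By \eqref{trace1},
$\int_{I_{\eta'}}(e_1^2+e_2^2)\,d\mu\le2\eta'$. Then \eqref{CD} and \eqref{holder}, with $\varepsilon=1/2$, give the
bound $C\eta'^{\,2}(\eta/\eta')^{1/2}$. If $\eta<\ell_n$, then
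\[
\Lambda_n(I_\eta\times I_{\eta'})\le4\eta'^{\,2}\varrho_n(I_\eta)\le C\eta'^{\,2}(\eta/\ell_n)^a,
\]
which suffices when $\eta'\le\ell_n$. When $\eta<\ell_n<\eta'$, the first case also gives the bound
$C\eta'^{\,2}(\ell_n/\eta')^a$, and we take the geometric mean of the two.
\end{proof}

\section{Asymptotic analysis. Proofs of the theorems}\label{sec:proofs}

The statements are invariant under increasing affine changes of the variable. So a compactly supported measure may be
assumed to have a support of diameter less than $1$, and the point under consideration may be moved to the origin.

\subsection{Deformations of the measure. Proof of Theorem~\ref{thm:meso}}

As is customary (see e.g.\ \cite{IK}), we differentiate along a deformation. Given $g$, let $\varrho_{n,t}$, $\Var_t$
and $\Cov_t$ refer to the measure $e^{tg}\mu$. By Heine's formula, $D_n(e^{tg}\mu)/D_n(\mu)$ is the expectation of
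$e^{tX_n(g)}$. The second derivative of its logarithm is $\Var_tX_n(g)$, and therefore
\begin{equation}\label{tilt}
\log\frac{D_n(e^g\mu)}{D_n(\mu)}=\int g\,d\varrho_n+\int_0^1(1-t)\Var_tX_n(g)\,dt .
\end{equation}
Likewise, for a Borel set $A$,
\begin{equation}\label{response}
\frac d{dt}\varrho_{n,t}(A)=\Cov_t\big(X_n(\one_A),X_n(g)\big).
\end{equation}
By \eqref{var}, $\Var_tX_n(\one_A)\le\varrho_{n,t}(A)$, so that for $0\le t\le1$
\begin{equation}\label{stable}
\Big|\sqrt{\varrho_{n,t}(A)}-\sqrt{\varrho_n(A)}\Big|\le\frac12\sup_{0\le t'\le1}\sqrt{\Var_{t'}X_n(g)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:meso}]
In case (a), \eqref{kernel} follows from Lemmas~\ref{lem:a} and \ref{lem:scales}(i). In case (b) it follows from
Lemma~\ref{lem:b}.

Let $g=f_n$ and fix $t\in[0,1]$. The function $\big(\frac{f(x)-f(y)}{x-y}\big)^2(1+x^2)(1+y^2)$ is bounded and
continuous. Hence $\Var_tX_n(f_n)\le C_f$ by \eqref{apriori}, and $\Var_tX_n(f_n)\to\sigma_f^2$ provided that
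\eqref{kernel} holds for the measures $e^{tf_n}\mu$.

In case (a) it does, because the family $\{e^{tf(x/r)}\mu:r>0\}$ is uniform. Indeed, the functions $f(\eta x/r)$ are
uniformly bounded, and any sequence of them has a subsequence that converges at every $x\ne0$. In case (b),
\eqref{stable} shows that $\varrho_{n,t}-\varrho_n$ has total variation $\OO\big(\varrho_n(I_\eta)^{1/2}\big)$ on
$I_{R\eta}$, for each fixed $R$. So $e^{tf_n}\mu$ satisfies (b) as well.

Now \eqref{clt} follows from \eqref{tilt} by dominated convergence. Applied to all real multiples of $f$, it gives the
convergence of the Laplace transforms, and with it the convergence in law.
\end{proof}

\subsection{Singular statistics. Proof of Theorem~\ref{thm:FH} and of the corollaries}

Let $g(x)=\gamma\log|x|+s\one_{[0,\infty)}(x)$ with $\gamma,s\in\R$. The function
$\Phi(x,y)=\frac12\big(\frac{g(x)-g(y)}{x-y}\big)^2$ is homogeneous of degree $-2$. Cutting the plane into the dyadic
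dilates of the shell $\mathcal S=\{1/2\le\max(|x|,|y|)<1\}$, we write \eqref{var} as
\begin{equation}\label{shells}
\Var X_n(g)=\sum_{\eta\in2^{\Z}}\int_{\mathcal S}\Phi\,d\Lambda_n^\eta .
\end{equation}
The measure $\Phi\,dx\,dy$ is invariant under dilations, so it gives the same mass to $\mathcal S$ as to the set
$\{1/2\le|x|<1\}$. Thus
\begin{equation}\label{const}
\int_{\mathcal S}\Phi\,dx\,dy=\log2\int_0^\infty\Big(\frac{\gamma^2\log^2y}{(1-y)^2}
+\frac{s^2+\gamma^2\log^2y}{(1+y)^2}\Big)dy=(\pi^2\gamma^2+s^2)\log2 .
\end{equation}

\begin{lemma}\label{lem:var}
Uniformly in $\mu$ from a uniform family,
\[
\Var X_n(g)=\Big(\frac{\gamma^2}2+\frac{s^2}{2\pi^2}+o(1)\Big)\log n .
\]
For each $r>0$, the integral of $\Phi\,d\Lambda_n$ over the complement of $I_r\times I_r$ is bounded.
\end{lemma}

\begin{proof}
Only $\eta\le1$ contribute to \eqref{shells}. On $\mathcal S$, the function $\Phi$ is continuous off the axes and at
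most $C(1+\log^2\min(|x|,|y|))$. By Lemma~\ref{lem:scales}(v), for $0<\theta\le1$,
\[
\Lambda_n^\eta\big(\mathcal S\cap\{\min(|x|,|y|)<\theta\}\big)\le C\theta^{a/2}\min(1,\eta/\ell_n)^a .
\]
Hence the term with index $\eta$ is at most $C\min(1,\eta/\ell_n)^a$, which proves the last assertion. Also, $\Phi$ is
uniformly integrable on $\mathcal S$. By Lemma~\ref{lem:a}, for each $\varepsilon>0$ there is an $L$ such that every
term with $L\ell_n\le\eta\le1/L$ is within $\varepsilon$ of $\frac1{2\pi^2}\int_{\mathcal S}\Phi\,dx\,dy$. By
Lemma~\ref{lem:scales}(i),(iii), the number of these terms is $(1+o(1))\log_2n$. The remaining terms add up to
$\OO(\log L)$. We conclude by \eqref{const}.
\end{proof}

To treat the mean of the counting function we use the identity
\begin{equation}\label{step}
\one_{[0,\infty)}(x)=\frac12+\frac1\pi\int_{\eta_*}^\infty\Re\frac1{x-i\eta}\,d\eta+\kappa\Big(\frac x{\eta_*}\Big),
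\qquad\kappa(x)=\frac1\pi\arctan\frac1x,\quad\kappa(0)=\frac12,
\end{equation}
where $\eta_*=n^{-1-\delta}$, as in Lemma~\ref{lem:scales}.

\begin{lemma}\label{lem:zeros}
If $0$ is a bulk point of a compactly supported $\mu$, then $\varrho_n([0,\infty))=Z_n(0;\mu)+o(\log n)$.
\end{lemma}

\begin{proof}
The signed measure $\lambda=\varrho_n-\sum_{p_n(x)=0}\delta_x$ has total mass zero. By \eqref{stK}, its Stieltjes
transform is
\[
\mathcal C(z)=\frac{M_-'}{M_-}-\frac{M_-'}{M_-+M_+}=\frac{M_-'}{M_-}\int\frac{a_np_{n-1}p_n\,d\mu}{x-z}.
\]
So $|\mathcal C|\le2|M_-'|/\Im M_-$, and $|\mathcal C(i\eta)|\le\min(2/\eta,1/\eta^2)$. By \eqref{ratio},
$\eta\,\mathcal C(i\eta)\to0$ when $\eta\to0$ and $n\eta\to\infty$. Consequently
\[
\int_{\eta_*}^\infty|\mathcal C(i\eta)|\,d\eta\le(2\delta+o(1))\log n .
\]
Next, $\kappa(x)=\frac{x}{\pi(1+x^2)}+\OO\big(\frac1{1+x^2}\big)$, and $\eta_*|\mathcal C(i\eta_*)|\le2$. Since
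$|\lambda|\le2\varrho_n-\lambda$, Lemma~\ref{lem:scales}(ii) shows that $\int\kappa(x/\eta_*)\,d\lambda$ is bounded.
Integrate \eqref{step} against $\lambda$, and let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FH}]
We have $\widetilde\mu=e^g\mu$, where
\[
g=\sum_jg_j,\qquad g_j(x)=\gamma_j\log|x-\xi_j|+s_j\one_{[\xi_j,\infty)}(x),\qquad s_j=2\log c_j .
\]
The family $\{e^{tg}\mu:0\le t\le1\}$ is uniform at each $\xi_j$. Indeed, the blow-ups of $\mu$ at $\xi_j$ tend to a
multiple of Lebesgue measure, locally in total variation. The factor $e^{tg_j}$ is homogeneous about $\xi_j$, and the
other factors are continuous and positive there. Finally,
$\int_{|x-\xi_j|<\eta}|x-\xi_j|^{t\gamma_j}d\mu\le C\eta^{1+t\gamma_j}$ uniformly in $t$, so no mass concentrates at
$\xi_j$.

Lemma~\ref{lem:var} thus gives $\Var_tX_n(g_j)$, uniformly in $t$. For $j\ne l$, split the integral representing
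$\Cov_t(X_n(g_j),X_n(g_l))$ into a small square about $(\xi_j,\xi_j)$ and its complement. By the Cauchy--Schwarz
inequality and the last assertion of Lemma~\ref{lem:var}, both parts are $\OO(\sqrt{\log n})$. Now \eqref{tilt} yields
\begin{equation}\label{FH0}
\log\frac{D_n(\widetilde\mu)}{D_n(\mu)}=\int g\,d\varrho_n
+\sum_j\Big(\frac{\gamma_j^2}4+\frac{s_j^2}{4\pi^2}\Big)\log n+o(\log n).
\end{equation}

It remains to evaluate $\int g\,d\varrho_n$. The jumps are covered by Lemma~\ref{lem:zeros}. For the logarithm at
$\xi=\xi_j$, compare \eqref{FH0} for the single factor $(x-\xi)^2$ with the exact identity
\[
D_n\big((x-\xi)^2\mu\big)=D_{n+1}(\mu)K_{n+1}(\xi,\xi)=k_n^{-2}D_n(\mu)K_{n+1}(\xi,\xi).
\]
It holds because $K_{n+1}(\xi,\xi)$ is the first diagonal entry of the inverse of the Gram matrix of the powers
$(x-\xi)^k$, $0\le k\le n$. At a positive Lebesgue point, Lemma~\ref{lem:scales}(i) and $\omega_n(\ell_n)\le1$ give
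$n/C\le K_n(\xi,\xi)\le C/\ell_n$. So $K_{n+1}(\xi,\xi)=n^{1+o(1)}$, by Lemma~\ref{lem:scales}(iii). The comparison
shows that
\[
\int\log|x-\xi|\,d\varrho_n(x)=-\log k_n+o(\log n),
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
Take $A=[0,\infty)$ and $g=s\one_A$, $s=2\log c$. The family $\{e^{tg}\mu:0\le t\le1\}$ is uniform. By
\eqref{response} and Lemma~\ref{lem:var},
$\varrho_{n,1}(A)-\varrho_n(A)=\frac s{2\pi^2}\log n+o(\log n)$. Apply Lemma~\ref{lem:zeros} to both measures.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RMT}]
Let $\xi=0$. Totik \cite{To} proved that under our assumptions $n^{-1}K_n(x,x)e^{-nV(x)}$ tends to the equilibrium
density, uniformly in a neighborhood of $0$. So condition (b) holds whenever $\eta\to0$ and $n\eta\to\infty$.

Now let $g=s\one_{[0,\infty)}$, $s=2\log c$. By the extremal property of the kernel,
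$\varrho_{n,t}\le e^{|s|}\varrho_n$. Comparison with the Legendre weight on $[-1,1]$ gives
$K_n(x,x)\le C^n(1+|x|)^{2n}$, so $\varrho_n(\R\setminus I_R)\to0$ for some $R$. In \eqref{shells}, written for
$e^{tg}\mu_n$, the terms with $\eta\le1/n$ and with $\eta\ge2R$ therefore add up to at most
\[
s^2\varrho_{n,t}(I_{1/n})+s^2\varrho_{n,t}(\R\setminus I_R)=\OO(1).
\]
Each of the other terms is $\OO(1)$ by \eqref{apriori}, since $\Phi$ is now bounded on $\mathcal S$. Hence
$\Var_tX_n(g)=\OO(\log n)$. By \eqref{stable}, the measures $e^{tg}\mu_n$ satisfy (b) whenever $\eta\to0$ and
$n\eta/\log n\to\infty$. This covers all but $o(\log n)$ of the terms. By \eqref{kernel} and \eqref{const},
$\Var_tX_n(g)/\log n\to s^2/(2\pi^2)$, and we conclude by \eqref{tilt}.
\end{proof}

\subsection{The spectrum of $A_n$. Proof of Theorem~\ref{thm:LW}}

We may assume that $E=0$ and $\|J\|<1$. In the two-sided case let $J_0$ be the direct sum of the two restrictions of
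$J$; in the one-sided case let $J_0=J$. Write $\chi=\chi_n$ and
\[
B=\chi\one_{[0,\infty)}(J)(1-\chi),\qquad B_0=\chi\one_{[0,\infty)}(J_0)(1-\chi).
\]
Then $BB^*=A_n-A_n^2$, so the singular values $s_1\ge s_2\ge\dots$ of $B$ are the numbers $\sqrt{t(1-t)}$, where $t$
runs through the eigenvalues of $A_n$. Since $J-J_0$ has rank at most $2$, for every $\eta>0$
\begin{equation}\label{rank}
(1+J^2/\eta^2)^{-1}-(1+J_0^2/\eta^2)^{-1}\quad\text{has rank at most $4$ and norm at most $1$.}
\end{equation}

\medskip\noindent\emph{Step 1: for each $p\in(0,1]$, $\sum_ks_k^p=\OO(\log n)$.}
We use rational functions of Newman's type \cite{New}. Let $L=\lceil K\log_2n\rceil$, with $K$ to be chosen, and
$\eta=2^{-L}$. For $l\ge1$ put
\[
r_l(x)=\bigg(1+\prod_{j=0}^L\Big(\frac{2^{-j}-x}{2^{-j}+x}\Big)^{2l}\bigg)^{-1}.
\]
On $[\eta,1]$ all the fractions have modulus at most $1$, and one of them has modulus at most $1/3$. Also
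$0\le r_l\le1$ and $r_l(-x)=1-r_l(x)$. Thus
\[
|r_l-\one_{[0,\infty)}|\le9^{-l}+\one_{I_\eta}\quad\text{on }[-1,1].
\]
The commutator $[J,\chi]$ has rank at most $4$. If $r=P/Q$ has degree $d$, then $Q(J)[r(J),\chi]Q(J)$ is a linear
combination of the operators $J^i[J,\chi]J^j$ with $i,j<d$, and has rank at most $4d$. So $\chi r_l(J)(1-\chi)$ has
rank at most $8l(L+1)$.

Next, $\one_{I_\eta}(x)\le2(1+x^2/\eta^2)^{-1}$. By \eqref{rank}, the square of the fifth singular value of
$\chi\one_{I_\eta}(J)$ is at most $2\tr\chi(1+J_0^2/\eta^2)^{-1}\chi$. Each half line contributes at most
$\varrho_n(I_{\sqrt\eta})+n\eta$ to this trace. By Lemma~\ref{lem:scales}(iii),(iv), this is $\OO(n^{-2/p})$ if $K$ is
large enough. Altogether,
\[
s_{8l(L+1)+5}\le9^{-l}+Cn^{-1/p}.
\]
Since $\|B\|\le1$ and $B$ has rank at most $2n$, the claim follows.

We may assume that $p\le1$ in the theorem. By Step~1, the eigenvalues with $t(1-t)<\theta$ contribute
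$\OO(\theta^{p/2}\log n)$ to $\tr h(A_n)$, and there are $\OO_\theta(\log n)$ other eigenvalues. By approximation from
above and below, it is then enough to treat continuous $h$ with compact support in $(0,1)$. In case (ii) we may
further take $h(t)=\phi(\sqrt{t(1-t)})$, with $\phi$ Lipschitz and vanishing near $0$.

\medskip\noindent\emph{Step 2: the one-sided case.}
As in \cite{JK,KL}, we read the spectrum from the determinant \eqref{detA}. Let
$\pi_n=\frac1{\log n}\sum t(1-t)\delta_t$, the sum being over the eigenvalues of $A_n$. For each real $s$, the second
derivative of the logarithm of \eqref{detA} is the variance of $X_n(\one_{[0,\infty)})$ for the measure
$e^{s\one_{(-\infty,0)}}\mu$. This measure has a bulk point at $0$. By Lemma~\ref{lem:var},
\[
\int_0^1\frac{e^s\,d\pi_n(t)}{(1+(e^s-1)t)^2}\longrightarrow\frac1{2\pi^2}
=\frac1{2\pi^2}\int_0^1\frac{e^s\,dt}{(1+(e^s-1)t)^2}.
\]
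The case $s=0$ bounds the mass of $\pi_n$. Expanding in powers of $e^s-1$, we see that each weak limit of $\pi_n$ has
the moments of $dt/(2\pi^2)$. Hence $\pi_n\to dt/(2\pi^2)$, which proves (i).

\medskip\noindent\emph{Step 3: the two-sided case.}
Denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the trace and Hilbert--Schmidt norms. We show that
\begin{equation}\label{BB0}
\|B-B_0\|_2^2=o(\log n).
\end{equation}
Let $G$ and $G_0$ be the resolvents of $J$ and $J_0$ at $\pm i\eta$. The operator $G-G_0=G(J_0-J)G_0$ has rank at most
$2$ and norm at most $2/\eta$. It vanishes on the orthogonal complement of $G_0^*\delta_0$ and $G_0^*\delta_{-1}$, and
these two vectors live on opposite half lines. For $u=G_0^*\delta_0$ and $k\ge1$, summation by parts gives
\[
\eta\sum_{j\ge k}|u_j|^2=a_k\,|\Im(u_k\overline{u_{k-1}})|\le\tfrac12\big(|u_{k-1}|^2+|u_k|^2\big).
\]
Summing over $k=1,\dots,n$, we get $n\eta\|(1-\chi)u\|^2\le\|u\|^2$. The same holds for $G_0^*\delta_{-1}$, so
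\[
\|\chi(G-G_0)(1-\chi)\|_1\le\frac4\eta\min\big(1,(n\eta)^{-1/2}\big).
\]
By \eqref{step}, $B-B_0=X+Y$, where $X$ comes from the integral and $Y$ from $\kappa$. The last display gives
$\|X\|_1\le C(\delta\log n+1)$. Since $\kappa(x)^2\le C/(1+x^2)$, Lemma~\ref{lem:scales}(ii) and \eqref{rank} give
$\|Y\|_2\le C_\delta$. Moreover $\|Y\|\le1$, hence $\|X\|\le3$ and $\|X\|_2^2\le3\|X\|_1$. As $\delta$ is arbitrary,
\eqref{BB0} follows.

Let $s_k^0$ be the singular values of $B_0$. By Mirsky's inequality, $\sum(s_k-s_k^0)^2\le\|B-B_0\|_2^2$. For $\phi$
as in Step~1 we have $|\phi(s)-\phi(s')|\le C(s+s')|s-s'|$. By the Cauchy--Schwarz inequality, Step~1 and
\eqref{BB0},
\[
\sum_k\phi(s_k)=\sum_k\phi(s_k^0)+o(\log n).
\]
The last sum consists of two one-sided traces, and (ii) follows from (i). For the entropy, $\mathcal I(h)=\pi^2/3$.
\qed

\subsection{Ergodic matrices. Proof of Theorem~\ref{thm:erg}}

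Kotani's theorem for Jacobi matrices \cite{Si,Mi} states that, almost surely, the spectral measures of both
restrictions of $J$ have positive density at almost every $E$ with $\mathcal L(E)=0$. Almost all of these energies are
then positive Lebesgue points of both measures. The first assertion follows from Theorem~\ref{thm:LW}(ii) and Fubini's
theorem.

Let $\mathcal L(E)>0$. By the theorem of Oseledets, the equation $Ju=Eu$ has almost surely two linearly independent
solutions, one decaying exponentially at $+\infty$ and the other at $-\infty$. Gluing them, we obtain for each $j$ a
vector $\psi_j\in\ell^2(\Z)$ with $(J-E)\psi_j=\delta_j$. In particular, $E$ is not an eigenvalue, and the resolvent $G$
at $E\pm i\eta$ satisfies $\|G\delta_j\|\le\min(\|\psi_j\|,1/\eta)$.

Let $\Theta_j$ be the projection onto the sites $k\ge j$. Then $[\Theta_j,G]=G[J,\Theta_j]G$, so that
\[
\|[\Theta_j,G]\|_1\le2a_j\min\big(\|\psi_{j-1}\|\,\|\psi_j\|,\ \eta^{-2}\big).
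\]
The right hand side is integrable over $\eta\in(0,\infty)$. Letting $\eta_*\to0$ in \eqref{step}, we conclude that
\[
Y_j=\big\|[\Theta_j,\one_{[E,\infty)}(J)]\big\|_1<\infty\qquad\text{almost surely}.
\]
By stationarity, the law of $Y_j$ does not depend on $j$. Finally, $\chi_n=\Theta_{-n}-\Theta_n$, and the entropy
function is at most $2\sqrt{t(1-t)}$. Hence $S_n(E)\le2\|B\|_1\le2(Y_{-n}+Y_n)$, which is bounded in probability. \qed

\section{Optimality of the remainder}\label{sec:sharp}

Here we prove Proposition~\ref{prop:sharp}. Consider one-sided matrices with $a_k=1/2$ and real $b=(b_k)\in\ell^1$.
Their spectral measures are absolutely continuous on $(-1,1)$, with a continuous positive density \cite[Chapter~7]{Ne}.
Put
\[
W_n(b)=\tr(A_n-A_n^2)=\Var X_n(\one_{[0,\infty)}).
\]
Since $0$ is never an eigenvalue, $W_n$ is continuous on $\ell^1$. Suppose that the proposition fails. By Baire's
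theorem, there are a constant $K$ and an open ball in $\ell^1$ on which
\begin{equation}\label{baire}
\Big|W_n(b)-\frac{\log n}{2\pi^2}\Big|\le K\varepsilon_n\log n\qquad\text{for all }n\ge2 .
\end{equation}
For some finitely supported $b$ and some $v\ne0$, this ball contains all the sequences $b+v\delta_n$.

Let $n$ lie beyond the support of $b$, and let $\eta\to0$, $n\eta\to\infty$. For the sequence $b$ itself,
$M_+(z)=-z+\sqrt{z^2-1}$, so $M_+(\eta z)\to i$. By \eqref{free}, also $M_-(\eta z)\to i$. Passing to $b+v\delta_n$
does not change $M_-$, and by the recurrence relation it adds $2v$ to $1/M_+$. For the perturbed matrices, then,
$M_+(\eta z)\to1/(2v-i)$. With $\zeta=i$, the matrix $\mathbf H_\zeta(\eta z)$ tends to a constant one, and
$T(\eta z)\to1/(1+v^2)$ by \eqref{T}. The last paragraph of the proof of Proposition~\ref{prop:key} now gives
\eqref{kernel} with the additional factor $1/(1+v^2)$ on the right.

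Insert this in \eqref{shells}. The terms with $\eta_*<\eta\le1/n$ add up to $\OO(\delta\log n+1)$, by \eqref{apriori}.
Those with $\eta\le\eta_*$ add up to at most $\varrho_n(I_{\eta_*})$. This is bounded, by Lemma~\ref{lem:scales}(ii)
for $b$ and by \eqref{rank} for the rank one perturbation. Hence
\[
W_n(b+v\delta_n)=\Big(\frac1{1+v^2}+o(1)\Big)\frac{\log n}{2\pi^2},
\]
which contradicts \eqref{baire}. \qed

\end{document}
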